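\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{invariant}[theorem]{Invariant}
\newcommand{\eps}{\epsilon}
\newcommand{\tO}{\tilde{O}}
\renewcommand{\phi}{\varphi}

\title{Deterministic Fully Dynamic $2$-Approximate Weighted Vertex Cover\\ in Polylogarithmic Worst-Case Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic data structure that maintains a $2$-approximate minimum vertex cover of a fully dynamic graph with $n$ nodes in $(\log n)^{O(1)}$ \emph{worst-case} time per update. The ratio is exactly $2$. The result also holds when the nodes have integer costs between $1$ and $U$, and the update time is then $(\log nU)^{O(1)}$. Bhattacharya, Henzinger and Italiano obtained ratio $2+\eps$ for unit costs in $O(\log n/\eps^2)$ amortized time. For ratio $2$, the best published deterministic bounds are $O(\sqrt m\,)$ worst-case time, where $m$ is the number of edges, and $n^{1/2+o(1)}$ amortized time, both for unit costs.
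\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an undirected graph with $n$ nodes and $m$ edges, in which each node $v$ has a cost $c(v)>0$. A \emph{vertex cover} is a set of nodes that meets every edge, and we seek one of minimum total cost. A \emph{fractional matching} puts nonnegative weights on the edges so that each node $v$ receives total weight at most $c(v)$. Its size, the sum of all the weights, is a lower bound on the cost of every vertex cover. A node that receives exactly $c(v)$ is \emph{tight}.

If we raise the edge weights greedily until every edge has a tight endpoint, the tight nodes form a $2$-approximate vertex cover~\cite{BYE}. This takes linear time. No smaller constant is achievable in polynomial time under the unique games conjecture~\cite{KR}, and a recent preprint~\cite{OAI} obtains the same threshold assuming only $P\ne NP$.

We study the problem when edges are inserted and deleted one at a time. One would like to keep the static ratio $2$, to use no randomness, and to spend only polylogarithmic time on every single update. We show that these three goals can be met together.

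\subsection{Previous work.}

Onak and Rubinfeld~\cite{OR} maintained a constant approximation in polylogarithmic amortized time with a randomized data structure. For unit costs, ratio $2$ follows from any maximal matching. Baswana, Gupta and Sen~\cite{BGS} maintained one in $O(\log n)$ amortized time, Solomon~\cite{Sol} in $O(1)$ amortized time, and Bernstein, Forster and Henzinger~\cite{BFH} in polylogarithmic worst-case time. All these results are randomized, and they assume that the updates do not depend on the random choices.

The first deterministic constant approximation with polylogarithmic update time is due to Bhattacharya, Henzinger and Italiano~\cite{BHI}. Their ratio is $2+\eps$ and their amortized update time is $O(\log n/\eps^2)$. Constant amortized time was then obtained for a larger constant ratio~\cite{BCH,GKKP}, and Bhattacharya and Kulkarni~\cite{BK} obtained ratio $2+\eps$ in $O(1/\eps^2)$ amortized time. Worst-case bounds for ratio $2+\eps$ began with the $O(\log^3 n)$ bound, for fixed $\eps$, of Bhattacharya, Henzinger and Nanongkai~\cite{BHN}. It was improved in~\cite{BHNW}, and then to $O(\log n/\eps^2)$ by Solomon, Uzrad and Zhang~\cite{SUZ}. The last two papers allow costs. All these bounds are polynomial in $1/\eps$, so they give nothing useful for ratio $2$.

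The published deterministic results for ratio $2$ go through maximal matchings. Neiman and Solomon~\cite{NS} achieved $O(\sqrt m\,)$ worst-case time. Bernstein, Bhattacharya, Kiss and Saranurak~\cite{BBKS} achieved $\tO(n^{8/9})$ amortized time, which Chuzhoy, Khanna and Song~\cite{CKS} reduced to $n^{1/2+o(1)}$.

\subsection{Our results.}

We deterministically maintain a $2$-approximate minimum cost vertex cover in $(\log nU)^{O(1)}$ worst-case time per update, where the costs are integers in $[1,U]$ (Theorem~\ref{th:main}). Compared with~\cite{BHI}, this removes the $\eps$, the amortization and the restriction to unit costs. Compared with~\cite{NS,CKS}, it lowers the update time for vertex cover from polynomial to polylogarithmic. Table~\ref{table} lists the bounds.

The cover $C$ comes with a fractional matching of size at least $c(C)/2$. For unit costs, a fractional matching is at most $3/2$ times as large as a maximum matching. Hence $|C|$ also estimates the maximum matching size within a factor of $3$.

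The result has three limitations. The exponent of the logarithm is large, so for fixed $\eps$ the $(2+\eps)$-approximations are faster, and we leave open whether ratio $2$ is possible deterministically in constant time. The cover is accessed through the same constant-time queries as in~\cite{BHI}, but one update may switch to a cover prepared in the background, so we do not bound the number of nodes that change. Finally, we do not maintain a maximal matching.

\begin{table}[t]
\centering
\begin{tabular}{||c|c|c|c||}
\hline
\textbf{Ratio} & \textbf{Update Time} & \textbf{Data Structure} & \textbf{Reference}\\
\hline\hline
$2$ & $O(1)$ amortized & randomized & \cite{Sol}\\ \hline
$2$ & $(\log n)^{O(1)}$ worst-case & randomized & \cite{BFH}\\ \hline
$2+\eps$ & $O(\log n/\eps^2)$ amortized & deterministic & \cite{BHI}\\ \hline
$2+\eps$ & $O(1/\eps^2)$ amortized & deterministic & \cite{BK}\\ \hline
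$2+\eps$ & $O(\log n/\eps^2)$ worst-case & deterministic & \cite{SUZ}\\ \hline
$2$ & $O(\sqrt m\,)$ worst-case & deterministic & \cite{NS}\\ \hline
$2$ & $n^{1/2+o(1)}$ amortized & deterministic & \cite{CKS}\\ \hline\hline
$2$ & $(\log n)^{O(1)}$ worst-case & deterministic & This paper\\ \hline
\end{tabular}
\caption{Fully dynamic vertex cover with unit costs.}
\label{table}
\end{table}

\subsection{Our techniques.}

As in~\cite{OR,BHI}, we build a fractional matching level by level, with light edges where the degrees are large. A node can afford to scan its edges only after it has lost a noticeable part of its weight. Between scans it is only nearly tight, and this is where the $\eps$ in earlier work comes from.

To make a node exactly tight, we give it many neighbors, called \emph{donors}, that hold back a small fraction $\kappa$ of their capacity. The node places whatever capacity it has left on the edges to its donors. It can repair this placement after a deletion without any scan. This resembles the way a node takes a mate from a lower level in~\cite{BGS}. The donors are not tight, so they move on to the next level.

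The next level must be much sparser than the present one. We achieve this by coloring the donors and \emph{discarding} the edges between different colors. After the last level, the nodes that are not tight fall into many independent sets, and there may be edges between these sets. We leave only the most expensive set out of the cover, together with some nodes whose neighbors are all tight. The idea of omitting the most expensive color class is due to Hochbaum~\cite{Hoc}. In our setting, omitting a node saves its whole cost, whereas keeping a former donor wastes only an $O(\kappa)$ fraction of its cost. If $1/\kappa$ is much larger than the number of colors times the number of levels, one omitted set pays for all the waste.

Discarding edges also gives the worst-case bound. Donors created in different batches of updates get different colors. A new donor therefore never disturbs an old one, and repairs do not cascade. This lets us process each of $O(\log n)$ successive batches in time nearly linear in its own size. Turning such a guarantee into a worst-case update time is a known idea~\cite{NSa,Kiss}, related to the background rebuilding in~\cite{SUZ}. We prove the version that we need.

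\section{Deterministic Fully Dynamic $2$-Approximate Vertex Cover}
\label{sec:vc}

The node set $V$ and the integer costs $c(v)\in[1,U]$ are fixed. The graph is simple and starts with no edges. We work on a RAM with words of $\Theta(\log nU)$ bits and initially zero memory. From now on, $\tO(\cdot)$ hides factors polynomial in $\log nU$.

Section~\ref{sec:hier} defines a hierarchy of graphs and extracts a $2$-approximate cover from it. Section~\ref{sec:batch} maintains the hierarchy under a few batches of updates, assuming a result about one level (Theorem~\ref{th:level}). Section~\ref{sec:worst} then derives the following theorem. Sections~\ref{sec:prelim} and~\ref{sec:level} prove the result about one level.

\begin{theorem}
\label{th:main}
After $\tO(n)$ preprocessing time, we can deterministically maintain a vertex cover of cost at most twice the minimum in a fully dynamic graph, with worst-case update time $(\log nU)^{O(1)}$. Queries for the cost of the cover and for the membership of a node take $O(1)$ time, and the cover can be listed in $O(1)$ time per node.
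\end{theorem}

We use the following parameters, where $c_0$ is a sufficiently large absolute integer constant.
\begin{gather*}
B=\lceil 2\log_2 n\rceil+2,\qquad \eta=\frac1{100B},\qquad K=c_0B^9,\qquad q=16K,\qquad J=\lfloor\log_K nU\rfloor+1,\\
\kappa=\frac1{2000JBq},\qquad \rho=\frac{\kappa^2}{128},\qquad W=\frac{2K}{\rho},\qquad \Lambda=\frac2\rho .
\end{gather*}
These parameters and their inverses are $\tO(1)$. Constants hidden by $O(\cdot)$ are absolute and do not depend on $c_0$. Given weights $x$ on the edges, $x(v)$ denotes the total weight of the edges at $v$.

\subsection{The hierarchy and its properties.}
\label{sec:hier}

\begin{definition}
A \emph{layer} is a graph $H$ with positive node \emph{capacities} $b(v)\ge\deg_H(v)$, in which some nodes are marked \emph{fresh}.
\end{definition}

\begin{definition}
\label{def:red}
A \emph{reduction} of a layer $H$ puts nonnegative weights $x$ on its edges so that $x(v)\le b(v)$ for all $v$. A node \emph{survives} if $x(v)<b(v)$. The reduction gives each survivor a \emph{symbol} in $\{0,\dots,Bq\}$ and marks some survivors as fresh.

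The \emph{reduced layer} $H'$ consists of the survivors, with these marks and with capacities $(b(v)-x(v))/K$. An edge of $H$ between two survivors belongs to $H'$ iff its endpoints have the same symbol or one of them is fresh in $H'$. A reduction must satisfy Invariants~\ref{inv:deg}--\ref{inv:fresh}.
\end{definition}

\begin{invariant}
\label{inv:deg}
Every survivor has $\deg_{H'}(v)\le (b(v)-x(v))/K$, so that $H'$ is a layer.
\end{invariant}

\begin{invariant}
\label{inv:sym}
Every survivor with a nonzero symbol has $b(v)-x(v)\le3\kappa\, b(v)$.
\end{invariant}

\begin{invariant}
\label{inv:fresh}
Every fresh node of $H'$ is fresh in $H$. A survivor that is fresh in $H$ but not in $H'$ has $b(v)-x(v)\le(1-1/250)\,b(v)$.
\end{invariant}

A \emph{hierarchy} is a sequence of layers $H_0,\dots,H_J$, each obtained from the previous one by a reduction. The layer $H_0$ is $G$, with capacities $n\cdot c(v)$ and with every node fresh. Each node of $H_J$ has received $J$ symbols, and we call this sequence its \emph{label}. Let $Z$ be the set of fresh nodes of $H_J$. The \emph{class} $S_\lambda$ consists of the other nodes of $H_J$ that have label $\lambda$.

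\begin{theorem}
\label{th:structure}
Let $S$ be a class of maximum cost in a hierarchy. Then $C=V\setminus(Z\cup S)$ is a vertex cover of $G$, and its cost is at most twice the size of a fractional matching.
\end{theorem}

\begin{proof}
The capacities in $H_J$ are at most $nU/K^J<1$, so $H_J$ has no edges. Consider an edge of $G$ between two nodes of $H_J$. For some $j$, it lies in $H_j$ but not in $H_{j+1}$. Its endpoints therefore have different labels, and neither is fresh in $H_{j+1}$. By Invariant~\ref{inv:fresh}, neither is in $Z$. Hence $Z\cup S$ is independent and $C$ is a vertex cover.

Let $x_j$ denote the weights in the reduction of $H_j$, and put $y=\frac1n\sum_{j<J}K^jx_j$. The \emph{slack} $s(v)=c(v)-y(v)$ is zero if $v$ is not in $H_J$. Otherwise it is $K^J/n$ times the capacity of $v$ in $H_J$. So $y$ is a fractional matching.

If the label of $v$ has $k$ nonzero symbols, then $s(v)\le(3\kappa)^kc(v)$ by Invariant~\ref{inv:sym}. If $v$ is in the class with the all-zero label, then it lost its freshness at some level, and $s(v)\le(1-1/250)c(v)$ by Invariant~\ref{inv:fresh}. Every class costs at most $c(S)$. Summing over all labels gives
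\[
\sum_{v\notin Z}s(v)\le c(S)\left(1-\frac1{250}+(1+3\kappa Bq)^J-1\right)\le c(S),
\]
because $(1+3\kappa Bq)^J\le e^{3/2000}<1+1/250$. It follows that
\[
c(C)=\sum_{v\notin Z}\big(y(v)+s(v)\big)-c(S)\le\sum_{v\in V}y(v)=2\sum_{e\in E}y(e).\qedhere
\]
\end{proof}

\paragraph{Query time.}
We keep a list of the nodes outside $H_J$, a list of the nonempty classes, and a list of the members of each class. The classes are also stored in search trees ordered by label and by cost. Each node records whether it is outside $H_J$, in $Z$, or in a class, and in the last case it points to its class. We store $c(C)$ and a pointer to $S$. This supports the queries of Theorem~\ref{th:main}, and changing the record of one node takes $\tO(1)$ time.

\subsection{Handling a batch of updates.}
\label{sec:batch}

A \emph{batch} inserts or deletes $t$ edges of $G$, which we call the \emph{batch edges}. We count the preprocessing as the first batch, and we allow at most $B$ batches in all.

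For a quantity $f$, let $f^-$ and $f^+$ be its values before and after the batch. Quantities attached to an absent node or edge are zero. For a set $A$ of nodes we write
\[
f[A]=\sum_{v\in A}\big(f^-(v)+f^+(v)\big).
\]
We write $\|\Delta f\|$ for the sum of $|f^+-f^-|$ over all nodes or all edges, as appropriate.

\begin{definition}
\label{def:change}
A change to a graph is described by the list of its modifications and a set $R$ of \emph{reset} nodes. Every node that appears, disappears or changes its freshness must be reset. Every edge that appears or disappears must be a batch edge or have a reset endpoint. For a layer, the \emph{volume} of the change is $\mu=\|\Delta b\|+b[R]$. Its \emph{count} $\nu$ is the number of nodes that are reset or change their capacity.
\end{definition}

We need both measures. The volume controls how much restructuring a change can cause. The count includes arbitrarily small changes of capacity, which must be passed on to keep nodes exactly tight.

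\begin{theorem}
\label{th:level}
We can deterministically maintain a reduction of a layer $H$ through $B$ batches. If a batch changes $H$ with volume $\mu$ and count $\nu$, then we spend $\tO(\mu+\nu+t)$ arithmetic and pointer operations, and $H'$ changes with volume and count
\[
\mu'\le\mu/2+\tO(t),\qquad \nu'\le\nu+\tO(\mu+t).
\]
Every node whose symbol changes is reset in $H'$.
\end{theorem}

The proof appears in Section~\ref{sec:level}.

\begin{lemma}
\label{lm:batch}
After $\tO(n)$ preprocessing time, we can maintain a hierarchy and its cover through $B-1$ further batches, spending $\tO(t+1)$ time on each batch of $t$ edges.
\end{lemma}

\begin{proof}
In the empty graph, every node is fresh and has symbol $0$ at every level. This state can be set up directly. A batch changes $H_0$ with volume and count zero. We apply Theorem~\ref{th:level} to the layers in order. The first recurrence bounds every volume by $\tO(t)$. The second then bounds every count by $J\cdot\tO(t)=\tO(t)$. So $\tO(t+1)$ operations suffice, including those that update the classes.

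The construction in Section~\ref{sec:level} enlarges the common denominator of the capacities by a fixed factor of size $\tO(1)$ per level. Hence all numbers have $\tO(1)$ bits, and each operation takes $\tO(1)$ time.
\end{proof}

\subsection{Bounding the worst-case update time.}
\label{sec:worst}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $h=B-2$, so that $2^h\ge n^2$. Let $G_\tau$ be the graph after update $\tau$. For $0\le i\le h$ and each positive multiple $\tau$ of $2^i$, we build a \emph{version} $D_i(\tau)$ of the structure in Lemma~\ref{lm:batch} that represents $G_\tau$.

Let $\tau'$ be the one of $\tau-2\cdot2^i$ and $\tau-3\cdot2^i$ that is divisible by $2^{i+1}$. The \emph{parent} of $D_i(\tau)$ is $D_{i+1}(\tau')$, except that it is the initial structure if $i=h$ or $\tau'\le0$. A version is obtained from its parent by one batch, the difference between their graphs, which has at most $3\cdot2^i$ edges. So every version results from at most $h+1=B-1$ batches after the preprocessing. We find the batch from the log of updates. For $i=h$ we also use the edge list of $G_{\tau-2^h}$.

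By Lemma~\ref{lm:batch}, building $D_i(\tau)$ takes $\tO(2^i)$ time. For $i\ge1$ we spread this work evenly over the updates $\tau+1,\dots,\tau+2^i$. We build $D_0(\tau)$ at the end of update $\tau$ and answer queries from it. In both cases the parent is ready, since $\tau'+2^{i+1}\le\tau$. The work per update is $\tO(1)$.

It remains to let the versions share memory. Each version writes only to its own buffer, which is an array indexed by memory address, and it lists the addresses it has written. To read an address, it uses its nearest ancestor, possibly itself, that has written there.

Suppose that $D_k(\tau)$ is being built or queried at time $T$. Then $\tau\ge T-2^k$, and an ancestor $D_i(\sigma)$ has $\sigma\ge T-2^k-3(2^i-2^k)\ge T-3\cdot2^i$. So $D_i(\sigma)$ is not needed after time $\sigma+3\cdot2^i$, and we erase its buffer during the next $2^i$ updates. Five buffers for each $i$, used in rotation, are therefore enough.

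Each address keeps a mask of $5(h+1)$ bits that shows which buffers hold a value for it. Each version keeps the mask of its own and its ancestors' buffers. A read takes the bitwise AND of the two masks and finds the set bit with the smallest $i$, using the initial structure if there is none. This takes $O(1)$ time by table lookup, so the query times are preserved. The approximation ratio follows from Theorem~\ref{th:structure}.
\end{proof}

\section{Maintaining a Reduction: Preliminaries}
\label{sec:prelim}

We will use one observation repeatedly. Suppose that a decision about a node is revised only when a \emph{single} batch moves some quantity by more than $\eta\theta$, for a threshold $\theta$. Then each revision can be charged to the current batch. Moreover, the quantity drifts by at most $B\eta\theta=\theta/100$ between revisions.

\subsection{Maintaining a capped matching.}

The first subroutine is a weighted relative of the kernel in~\cite{BHI}. Its input is a graph with capacities $a(v)$ and \emph{floors} $0<\phi(v)\le a(v)$, where $\deg(v)\le\Lambda\phi(v)$. It maintains edge weights $z(e)\in[0,W]$ and marks every node as \emph{open} or \emph{full}. Write $r(v)=a(v)-z(v)$.

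\begin{invariant}
\label{inv:r}
A full node has $0.99\phi(v)\le r(v)\le2.01\phi(v)$. An open node has $r(v)>1.99\phi(v)$.
\end{invariant}

\begin{invariant}
\label{inv:cap}
Every edge between two open nodes has weight $W$.
\end{invariant}

\begin{lemma}
\label{lm:match}
Invariants~\ref{inv:r} and~\ref{inv:cap} can be maintained through $B$ batches. Suppose that a batch changes the graph as in Definition~\ref{def:change}, with reset set $R$, and changes the floors of the nodes in $P$. Put
\[
X=Wt+\|\Delta a\|+a[R]+\phi[P].
\]
Then there is a set $T\supseteq R\cup P$ such that only nodes of $T$ change their marks, and only batch edges and edges at $T$ change their weights. Both $\phi[T]$ and $\|\Delta z\|$ are $O(B^3X)$. The work is $\tO(X)$, plus $\tO(1)$ for each node that is reset or changes its capacity or floor.
\end{lemma}

\begin{figure}[htbp]
\centering
\fbox{\begin{minipage}{5.9in}
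\begin{enumerate}
\item Apply the change. Give weight zero to the new edges and to all edges at reset nodes. Mark the reset nodes full.
\item For each node that was touched by the end of Line 1 and has $r(v)<\phi(v)$, lower the weights of its edges until $r(v)=\phi(v)$, and mark it full.
\item \emph{Reopen} every touched full node, that is, mark it open. Then examine each edge between two open nodes that is new or has a reopened endpoint. Raise its weight until the weight is $W$ or an endpoint $v$ has $r(v)\le\phi(v)$.
\item Mark each touched node full if $r(v)\le2\phi(v)$, and open otherwise.
\end{enumerate}
\end{minipage}}
\caption{MATCH. A node is \emph{touched} if it is in $R\cup P$, or once the absolute changes of $r(v)$ during this batch add up to more than $\eta\phi(v)$.}
\label{fig:match}
\end{figure}

\begin{proof}
We run the procedure in Figure~\ref{fig:match} and let $T$ be the set of touched nodes.

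A node in $R\cup P$ ends the batch with $r(v)\ge\phi(v)$. In any other batch, Lines 2 and 3 ensure that $\min(r(v),\phi(v))$ falls by at most $\eta\phi(v)$. Hence $r(v)\ge0.99\phi(v)$. The other two bounds in Invariant~\ref{inv:r} follow from Line 4, since $r(v)$ has drifted by at most $\phi(v)/100$ since $v$ was last touched.

Now take an edge whose endpoints are both open at the end. Both were open while edges were being raised, because a node that stays full in Line 3 is never touched. Suppose that the edge was examined. Residuals only fall in Line 3, and both endpoints end with $r(v)>\phi(v)$, so the edge reached weight $W$. If it was not examined, then it is an old edge whose endpoints were open throughout, and it still has weight $W$. This proves Invariant~\ref{inv:cap}.

Line 1 removes total weight at most $Wt+a[R]$. So the nodes touched by then have total floor $O(X/\eta)=O(BX)$. In Line 2, a node lowers its edges by at most $\phi^+(v)+|a^+(v)-a^-(v)|$, for a total of $O(BX)$. The touched nodes now have total floor $O(B^2X)$.

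Unless it is reset, a reopened node has residual at most $2.01\max(\phi^-(v),\phi^+(v))$ plus its gains in this batch. The reopened nodes thus have total residual $O(B^2X)$. Every examined edge is a batch edge or has a reopened endpoint, so Line 3 adds total weight $O(B^2X)$. Hence $\phi[T]=O(B^3X)$. Finally, we visit only the batch edges and the at most $\Lambda\phi[T]$ old and new edges at $T$.
\end{proof}

\subsection{Making a node exactly tight.}

The second subroutine concerns one node $v$. The node has a \emph{demand} $d\ge0$ and a \emph{limit} $\ell(e)\ge0$ on each of its edges. Whenever $d>0$, we require
\begin{equation}
\label{eq:drain}
\sum_e\ell(e)\ge2d\qquad\text{and}\qquad\deg(v)\le\Lambda d.
\end{equation}
To \emph{drain} the demand is to maintain nonnegative weights on the edges at $v$ that respect the limits and add up to exactly $d$.

\begin{lemma}
\label{lm:drain}
Let $D=|d^+-d^-|+\|\Delta\ell\|$. The weights can be repaired with total change at most $2D$. Apart from the edges whose limits change, at most $1+\Lambda D$ edges change their weights.
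\end{lemma}

\begin{proof}
If $d^+=0$, we clear the at most $\Lambda d^-$ positive weights. Otherwise we first cut each weight down to its new limit. This removes at most $\|\Delta\ell\|$, and the sum is then within $D$ of $d^+$.

While the sum is too small, we raise the edge with the most room, until it reaches its limit or the sum is $d^+$. While the sum is too large, we lower the heaviest edge in the same way. In the first case the total room is at least $d^+$, and in the second case the total weight is at least $d^+$. So every step but the last moves at least $d^+/\deg(v)\ge1/\Lambda$.
\end{proof}

With two heaps, each step and each change of a limit takes $\tO(1)$ operations. Note that a very small change of the demand alters only one edge. This keeps small changes from multiplying across the levels.

\section{Maintaining a Reduction through $B$ Batches}
\label{sec:level}

We now prove Theorem~\ref{th:level}. Section~\ref{sec:algo} gives the algorithm, Section~\ref{sec:correct} verifies the invariants, and Section~\ref{sec:time} bounds the changes and the work.

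\subsection{The algorithm.}
\label{sec:algo}

In each batch we perform the five steps below, in order. No step depends on a later one. The weight $x(e)$ is the sum of the weights that $e$ gets in Steps 3--5. The \emph{residual} of a node after a step is $b(v)$ minus the weight it has received up to that step.

\paragraph{Step 1: Sizes.}
The \emph{size} $w(v)$ is the capacity that $v$ had when it was last reset. In addition to the nodes reset by the input, we reset every node with $|b^+(v)-b^-(v)|>\eta w(v)$. Let $R$ be the set of all reset nodes. We always have
\begin{equation}
\label{eq:size}
0.99\,w(v)\le b(v)\le1.01\,w(v),\qquad \deg(v)\le1.01\,w(v).
\end{equation}

\paragraph{Step 2: Donors and clients.}
Every node is either a \emph{donor} or a \emph{client}. A donor has a color in $\{1,\dots,Bq\}$. A client has a set of edges to donors, called its \emph{options}. We repair these roles as follows.
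\begin{enumerate}
\item[(a)] Let $A_0$ consist of $R$ and of every donor $v$ that gains more than $\eta\kappa w(v)/q$ batch edges.
\item[(b)] Remove the options that were deleted or have an endpoint in $A_0$. Let $A$ consist of $A_0$ and of every client $v$ that has just lost more than $\eta\kappa w(v)$ options.
\item[(c)] Apply Lemma~\ref{lm:static} below to the nodes of $A$ that are still present, using $q$ colors that no earlier batch has used. The nodes of $Y$ become donors. The other nodes of $A$ become clients, and their options are their edges to $Y$.
\end{enumerate}

\begin{lemma}
\label{lm:static}
For any set $A$ of nodes, we can find $Y\subseteq A$ and a $q$-coloring of $Y$ in $\tO(|A|+w[A])$ operations, with the following properties. Each $v\in A\setminus Y$ has at least $\kappa w(v)/2$ neighbors in $Y$. Each $v\in Y$ has at most $2\kappa w(v)/q$ neighbors of its own color in $Y$.
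\end{lemma}

\begin{proof}
Start with $Y=\emptyset$. Add a node $v\in A$ whenever it has fewer than $\kappa w(v)/2$ neighbors in $Y$, and remove it whenever it has more than $\kappa w(v)$. Each move of $v$ increases $\frac34\kappa\sum_{u\in Y}w(u)-|E(H[Y])|$ by at least $\kappa w(v)/4$. So the sizes of the moved nodes, counted with repetition, add up to at most $3w[A]$. By~\eqref{eq:size}, this bounds the work.

To color $Y$ we use the local search of Lov\'asz~\cite{Lov}. If a node of degree $k$ in $H[Y]$ has more than $2k/q$ neighbors of its own color, give it the color that is least used among its neighbors. This costs $O(k+q)$ operations and removes more than $k/q$ monochromatic edges. The total cost is $O(|A|+q^2w[A])$, and the claim follows since $k\le\kappa w(v)$.
\end{proof}

\paragraph{Step 3: The first matching.}
We run MATCH on $H$ with capacities $b$. The floor $\phi(v)$ is $\kappa w(v)$ for a donor and $\rho w(v)$ for a client. Let $z$ be the weights and $T$ the touched set. From now on, the words \emph{open} and \emph{full} refer to this matching.

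\paragraph{Step 4: Draining the clients.}
Each full client drains its whole residual, with limit $16\rho/\kappa$ on each of its options and limit zero on its other edges. All other nodes have demand zero.

\paragraph{Step 5: The second matching.}
Definition~\ref{def:red} does not allow us to discard an edge between a surviving donor and a fresh node. This step makes such edges few.

A fresh node $v$ of $H$ is declared \emph{eligible} if $b(v)-z(v)\ge w(v)/2$, and ineligible otherwise. We revise this decision only when $v\in R$ or when the batch changes $b(v)-z(v)$ by more than $\eta w(v)$. So $b(v)-z(v)$ is at least $0.49w(v)$ for an eligible node, and at most $0.51w(v)$ for an ineligible fresh node. In particular, eligible nodes are open.

Let $F$ be the bipartite graph formed by the full donors, the eligible nodes, and the edges of $H$ between these two sets. In $F$, a full donor has capacity $\kappa w(v)/2$ and an eligible node has capacity $w(v)/100$. Each floor is one fifth of the capacity. A node is reset in $F$ if it is in $R$, or if it enters or leaves either side. We run MATCH on $F$ and call its weights $z_F$. We call a node \emph{spent} if this second matching marks it full.

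Each spent full donor then drains its whole remaining residual, with limit $17z_F(e)$ on each edge $e$ of $F$. All other nodes have demand zero.

\paragraph{The output.}
The open nodes get symbol $0$. A full donor that is not spent gets its color as its symbol. The fresh nodes of $H'$ are the eligible nodes that are not spent. We reset in $H'$ the nodes of $R$ that belong to it, and every node whose survival, symbol or freshness has changed.

\subsection{Proof of the invariants.}
\label{sec:correct}

\begin{lemma}
\label{lm:roles}
Every client $v$ has at least $\kappa w(v)/3$ options. Every donor $v$ has at most $3\kappa w(v)/q$ neighbors that are donors of its color.
\end{lemma}

\begin{proof}
Consider the last batch in which $v$ was in $A$. Its size has not changed since. A client then had at least $\kappa w(v)/2$ options, and it has lost at most $\kappa w(v)/100$. Its remaining options still lead to donors, because a donor can lose its role only by entering $A_0$.

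A donor then had at most $2\kappa w(v)/q$ neighbors of its color. No later batch assigns this color. Hence a later edge between two donors of this color has no reset endpoint, and it must be a batch edge. The donor has gained at most $\kappa w(v)/(100q)$ of those.
\end{proof}

\begin{lemma}
\label{lm:correct}
The algorithm maintains a reduction of $H$. Its survivors are the open nodes and the full donors that are not spent.
\end{lemma}

\begin{proof}
We write $w$ for the size of the node under discussion. All floors are at least $\rho w$, so both calls to MATCH meet the degree requirement, by~\eqref{eq:size}.

A full client has demand between $0.99\rho w$ and $2.01\rho w$. By Lemma~\ref{lm:roles}, its limits add up to at least $16\rho w/3$. So~\eqref{eq:drain} holds. In Step 4 a donor receives at most $1.01w\cdot16\rho/\kappa\le0.13\kappa w$, and its residual remains at least $0.86\kappa w$.

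After the second matching, a full donor has residual between $0.36\kappa w$ and $2.01\kappa w$. By Invariant~\ref{inv:r}, a spent node has used at least half of its capacity in $F$. The limits of a spent full donor therefore add up to at least $17\kappa w/4$, and~\eqref{eq:drain} holds again. An eligible node receives at most $18w/100$ in Step 5. Its final residual is at least $(0.49-0.13\kappa-0.18)w\ge w/4$.

Thus the full clients and the spent full donors end with residual zero. The other full donors end with at least $0.36\kappa w$, and the open nodes with at least $\rho w$. This identifies the survivors.

\emph{Invariant~\ref{inv:deg}.} An edge of $H'$ joins two open nodes, two full donors of the same color, or two nodes of $F$ on opposite sides that are not spent. By Invariant~\ref{inv:cap}, an edge of the first kind has $z(e)=W$, and an edge of the third kind has $z_F(e)=W$. So an open node has degree at most $1.02w/W\le\rho w/K$ in $H'$. By Lemma~\ref{lm:roles}, a surviving full donor has degree at most $3\kappa w/q+\kappa w/(2W)\le0.36\kappa w/K$.

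\emph{Invariant~\ref{inv:sym}.} A full donor has residual at most $2.01\kappa w\le3\kappa b(v)$.

\emph{Invariant~\ref{inv:fresh}.} Only fresh nodes of $H$ can be eligible. An ineligible fresh node has residual at most $0.51w\le0.52b(v)$. A spent eligible node has received weight at least $w/200\ge b(v)/250$.
\end{proof}

\subsection{Bounding the changes and the work.}
\label{sec:time}

Fix a batch that changes $H$ with volume $\mu$ and count $\nu$. Let $M_k$ stand for any quantity of the form $O(B^k\mu)+\tO(t)$. The coefficient of $\mu$ in $M_k$ does not depend on $K$, $\kappa$, $\rho$ or $W$.

\begin{lemma}
\label{lm:volume}
The change to $H'$ obeys Definition~\ref{def:change}, and $\mu'\le\mu/2+\tO(t)$.
\end{lemma}

\begin{proof}
Whether an edge of $H$ belongs to $H'$ depends only on the survival, symbols and freshness of its endpoints. So our choice of reset nodes is valid. We now follow the volume through the five steps.

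\emph{Step 1.} A node that we reset has $w^-(v)+w^+(v)=O(|b^+(v)-b^-(v)|/\eta)$. Hence $w[R]=M_1$.

\emph{Step 2.} The donors added to $A_0$ have total size $\tO(t)$, so $w[A_0]=M_1$. At most $t+2w[A_0]$ options are removed, and each client added to $A$ accounts for more than $\eta\kappa w(v)$ of them. Hence
\begin{equation}
\label{eq:A}
\kappa\, w[A]=M_2 .
\end{equation}

\emph{Step 3.} Floors change only in $A$, and they are at most $\kappa w(v)$. By~\eqref{eq:A}, Lemma~\ref{lm:match} applies with $X=M_2$. So $\phi[T]$ and $\|\Delta z\|$ are $M_5$.

\emph{Step 4.} Limits change only on batch edges and on edges at $A$. Their total change is $O((t+w[A])\rho/\kappa)=M_2$. A node that starts or stops draining is in $T$, and its demand is $O(\phi(v))$. Every other demand changes by no more than the residual does. By Lemma~\ref{lm:drain}, the weights of this step change by $M_5$.

\emph{Step 5.} The nodes whose eligibility is revised have total size at most $w[R]+O(M_5/\eta)=M_6$. A node that starts or stops being a full donor is in $T$, and its capacity on that side of $F$ is $\phi(v)/2$. Capacities and floors in $F$ change only at nodes reset in $F$. So Lemma~\ref{lm:match} applies with $X=M_6$. Hence $\|\Delta z_F\|=M_9$, and the nodes touched in $F$ have total capacity $M_9$ in $F$. As in Step 4, the demands, the limits and the drained weights change by $M_9$.

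Altogether, the final residuals change by $M_9$. It remains to bound the old and new residuals of the nodes that are reset in $H'$. The nodes of $R$ contribute $M_1$. A node whose freshness changes had its eligibility revised, or it is an eligible node touched in $F$. Such nodes have total size $M_9$.

Consider any other node whose survival or symbol changes. It is in $A$, or in $T$, or it is a full donor touched in $F$. The Step 3 floors of these nodes add up to $M_9$. Such a node is full before or after the batch, so one of its two residuals is at most $2.01\phi(v)$. The other exceeds this by at most the change in its residual. These nodes therefore contribute $M_9$ as well.

Capacities in $H'$ are residuals divided by $K=c_0B^9$. So $\mu'=M_9/K\le\mu/2+\tO(t)$ when $c_0$ is large enough.
\end{proof}

\begin{lemma}
\label{lm:count}
We have $\nu'\le\nu+\tO(\mu+t)$, and the batch takes $\tO(\mu+\nu+t)$ operations.
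\end{lemma}

\begin{proof}
Call a node \emph{busy} if it is in $A$, is touched in either matching, or has its eligibility revised. The proof of Lemma~\ref{lm:volume} shows that the busy nodes have total size $\tO(\mu+t)$, because all floors are at least $\rho w(v)$. By~\eqref{eq:size}, they have $\tO(\mu+t)$ old and new edges.

Let $N$ be the set of endpoints of these edges and of the batch edges. Then $|N|=\tO(\mu+t)$. Every edge whose presence, matching weight or limit changes has both endpoints in $N$. A busy node outside $N$ is isolated before and after the batch, so it is one of the $\nu$ nodes changed by the input. Only busy nodes are reset in $H'$.

We now maintain a set $Q$ that contains all busy nodes and all nodes whose residual differs from its old value. After Step 3, we can take $Q$ to be $N$ together with the $\nu$ input nodes. The second matching adds nothing to $Q$.

Consider either round of draining. Only nodes of $Q$ repair their weights. By Lemma~\ref{lm:drain}, each of them passes a change to at most one node outside $N$, apart from $\Lambda M_9=\tO(\mu+t)$ further nodes in total. We add all these receivers to $Q$. A draining node outside $N$ is not busy, so it has residual zero after this round in both the old and the new state. We remove it from $Q$, which makes up for its one receiver. Thus $Q$ grows by at most $|N|+\tO(\mu+t)$ in each round. This proves the bound on $\nu'$.

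Outside the subroutines, the algorithm scans only the edges of busy nodes. This is enough to update the options, $F$ and $H'$. It also spends $\tO(1)$ operations on each changed capacity or weight. Lemmas~\ref{lm:match}, \ref{lm:drain} and~\ref{lm:static} bound the remaining work.
\end{proof}

Theorem~\ref{th:level} follows from Lemmas~\ref{lm:correct}, \ref{lm:volume} and~\ref{lm:count}. This completes the proof of Theorem~\ref{th:main}.

\end{document}
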